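# Galois conjugates of aspherical surfaces

Claude

*Autonomous unpublished manuscript*

MSC: 14F35 (14J29, 53C23)

Keywords: aspherical variety, conjugate variety, branched cover, CAT(0) space, Fermat curve

**Abstract**

We show that a Galois conjugate of an aspherical smooth projective variety need not be aspherical. This answers a question of Catanese. There are examples in every dimension at least 2. The basic one is a cover of the square of the Fermat quintic, branched over the graphs of three automorphisms. For one choice of a fifth root of unity it carries a locally CAT(0) metric. For a conjugate choice it contains a 2-sphere of self-intersection $-2$. We also deduce that the aspherical surface has a fundamental group which is not good in the sense of Serre.

## 1. Introduction

Let $X$ be a smooth complex projective variety and $\sigma$ a field automorphism of $\mathbb C$. Applying $\sigma$ to the equations of $X$ gives the conjugate variety $X^\sigma$. Serre [14] discovered that $X$ and $X^\sigma$ can have different fundamental groups. In his survey [7], Catanese asks whether $X^\sigma$ must at least be aspherical when $X$ is, that is, whether it must have contractible universal cover. This paper shows that the answer is no.

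The familiar aspherical varieties suggest the opposite answer. Abelian varieties, Kodaira fibrations and free quotients of products of curves form classes that are stable under conjugation. By a theorem of Kazhdan [10], so do the arithmetic quotients of bounded symmetric domains. Within these classes the fundamental group can change, as Milne and Suh [11] and Bauer, Catanese and Grunewald [5] have shown, but asphericity survives. Moreover, $X$ and $X^\sigma$ always have the same profinite homotopy type, by Artin and Mazur [2]. I know of no earlier example in which conjugation destroys asphericity.

Our surfaces are easy to describe. Let $F$ be the projective Fermat curve with affine equation $x^n+y^n=1$, and let $\zeta\ne1$ be an $n$th root of unity. In $F\times F$ consider the graphs of the three automorphisms
$$(x,y)\mapsto(x,y),\qquad (x,y)\mapsto(\zeta x,y),\qquad (x,y)\mapsto(x,\zeta^{-1}y).$$
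After passing to an unbranched cover, we extract a square root along each graph. Our main result (theorem 4.1) is that the resulting smooth surface is aspherical if and only if $\zeta\ne e^{\pm2\pi i/n}$. For $n=5$, the values $\zeta=e^{4\pi i/5}$ and $\zeta=e^{2\pi i/5}$ give the counterexample.

The proof of asphericity rests on Allcock's theorem [1] that a cover of a CAT(0) space branched over a complete convex set is again CAT(0). He applies it repeatedly to treat branch loci whose components cross orthogonally, and we follow that plan. Our graphs are not orthogonal for the hyperbolic metric on $F$ unless $\zeta=-1$. We therefore use a flat metric on $F$ with large cone angles at the fixed points of the automorphisms. If an automorphism turns such a cone through an angle of at least $\pi$, then its graph and the diagonal behave as though they were orthogonal. The angle of rotation depends on $\zeta$ and is not a Galois invariant. It matters here that Allcock's theorem holds for singular spaces.

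For the two exceptional values of $\zeta$, the graphs bound an empty totally real triangle. Eight copies of it form a sphere in the branched cover. This is a version of Pham's vanishing cycle [12], and of the "simple triangle" obstruction to asphericity of line arrangements [8].

Two other ingredients are borrowed. The method of constructing the double covers is Atiyah's [4]. Nonpositively curved covers of the square of a surface, branched over the diagonal, were proposed by Gromov and studied by Stadler [16].

Section 2 collects the tools. Section 3 treats the local models, section 4 constructs the surfaces and proves the main theorem, and section 5 draws the consequences for conjugate varieties and their fundamental groups.

## 2. Background

Our reference for CAT(0) spaces is Bridson and Haefliger [6]. In such a space geodesics are unique, local geodesics are geodesics, and balls are convex. A product of CAT(0) spaces is CAT(0), and so is a two-dimensional Euclidean cone of angle at least $2\pi$. A metric space is called proper if its closed balls are compact. We need the following form of the Cartan–Hadamard theorem [6, II.4.1].

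**Theorem 2.1.** *The universal cover of a complete, connected, locally CAT(0) length space is CAT(0), and hence contractible.* □

Let $\Delta$ be a closed subset of a length space $P$. Following [1], a map $\pi:Q\to P$ from another length space is a *simple branched cover* over $\Delta$ if two conditions hold. Over $P-\Delta$ it must be a locally isometric covering map. Also, $d(y,z)=d(\pi y,\pi z)$ must hold whenever $y$ or $z$ lies over $\Delta$. We then identify $\Delta$ with its preimage. The next result is the case $\kappa=0$ of [1, theorem 3.1].

**Theorem 2.2 (Allcock).** *If $P$ is CAT(0) and $\Delta\subseteq P$ is complete and convex, then every simple branched cover of $P$ over $\Delta$ is CAT(0).* □

Our covers will first be given as topological spaces. For a continuous map $\pi:Q\to P$ to a length space, the *pulled-back metric* on $Q$ is
$$d(y,z)=\inf\{\,\ell(\pi\circ\gamma)\mid \gamma\text{ is a path in }Q\text{ from }y\text{ to }z\,\}.$$
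In the cases we consider it is a length metric, and $\pi$ preserves the lengths of paths. So pulling back in two stages has the same effect as pulling back by the composite.

**Lemma 2.3.** *Let $P$ be a proper CAT(0) space and $\Delta$ a nonempty closed convex subset. Let $\pi:Q\to P$ be a proper continuous map from a Hausdorff space. Suppose $\pi$ is a finite covering map over $P-\Delta$ and a bijection over $\Delta$. Then the pulled-back metric induces the given topology, makes $\pi$ a simple branched cover over $\Delta$, and is proper and CAT(0).*

*Proof:* Small balls in $P-\Delta$ are evenly covered, so over $P-\Delta$ the map $\pi$ is a local isometry and the two topologies agree.

Now take $z\in Q$ lying over $\Delta$. Since $\pi$ is proper and $z$ is the only point in its fiber, the preimages of the balls about $\pi z$ form a basis of neighborhoods of $z$.

Let $y\in Q$. By convexity, the geodesic from $\pi y$ to $\pi z$ stays in $\Delta$ once it has entered it. The part before it enters lifts to a path starting at $y$, and the rest has a unique lift. By the description of neighborhoods just given, the lifts combine to a continuous path from $y$ to $z$. Therefore $d(y,z)=d(\pi y,\pi z)$.

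It follows that $\pi$ is a simple branched cover, and that the balls about $z$ are the preimages of the balls about $\pi z$. This gives the assertions about the topology and properness. Theorem 2.2 gives the rest. □

Finally, we recall some standard facts about conjugation. The varieties $X$ and $X^\sigma$ are isomorphic as abstract schemes. By the Riemann existence theorem and the comparison theorem for étale cohomology [3, exposé XI], their finite covering spaces correspond. Corresponding covers have the same cohomology with finite constant coefficients, compatibly with pullback. In particular, $X$ and $X^\sigma$ have the same Betti numbers, and their fundamental groups have isomorphic profinite completions.

## 3. Branched covers of products of cones

This section supplies the local models for our surfaces. Let $K$ be a Euclidean cone of angle $\theta\ge2\pi$. We identify $K$ with $\mathbb C$ by sending the point with polar coordinates $(r,\phi)$ to $re^{2\pi i\phi/\theta}$. The letter $d$ always refers to the cone metric. Thus $d(z,0)=|z|$, and the rotations of $K$ are the multiplications by complex numbers $\omega$ of absolute value 1.

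We call a rotation $\omega$ *wide* if it moves each direction at the vertex a distance at least $\pi$ in the circle of directions, which has length $\theta$. Equivalently,
$$d(z,\omega z)=2|z|\qquad\text{for all }z\in K.$$

Give $K\times K$ the product metric, and consider its branched covers
$$Q_1=\{(z,w,s)\in\mathbb C^3\mid s^2=w-z\},$$
$$Q_2=\{(z,w,s,t)\in\mathbb C^4\mid s^2=w-z,\ \ t^2=w-\omega z\},$$
each with the metric pulled back from $K\times K$.

**Theorem 3.1.**

(i) *$Q_1$ is CAT(0).*

(ii) *If $\omega$ is wide, then $Q_2$ is CAT(0).*

*Example:* If $K$ is the Euclidean plane, then the only wide rotation is $\omega=-1$. In this case the two branch planes are orthogonal, which is the situation treated in [1]. When $\theta>2\pi$ there is a whole interval of wide rotations, and we will exploit this freedom.

The cover $Q_2$ is obtained from $Q_1$ by branching over the preimage of the graph of $\omega$. So we need to know when such a preimage is convex.

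**Lemma 3.2.** *Let $P$ be CAT(0), let $\Delta$ and $\Delta'$ be complete convex subsets, and let $\pi:Q\to P$ be a simple branched cover over $\Delta$. Suppose there is a point $o\in\Delta\cap\Delta'$ such that*
$$d(p,m)\ge d(p,o)\qquad\text{for all }p\in\Delta'\text{ and }m\in\Delta. \tag{3.1}$$
*Then $\pi^{-1}(\Delta')$ is convex in $Q$.*

*Proof:* By theorem 2.2, $Q$ is CAT(0). Let $\gamma$ be the geodesic joining points $\tilde p,\tilde q\in Q$ that lie over $p,q\in\Delta'$.

If $\gamma$ misses $\Delta$, then $\pi\circ\gamma$ is a local geodesic of $P$. It is therefore the geodesic from $p$ to $q$, and lies in $\Delta'$.

Suppose instead that $\gamma$ contains a point $m\in\Delta$. The definition of a simple branched cover and (3.1) give
$$d(\tilde p,\tilde q)=d(p,m)+d(m,q)\ \ge\ d(p,o)+d(o,q)=d(\tilde p,o)+d(o,\tilde q).$$
By uniqueness of geodesics, $\gamma$ passes through $o$. The part of $\gamma$ from $\tilde p$ to $o$ has length $d(p,o)$, and $\pi$ does not increase lengths. So this part projects to the geodesic from $p$ to $o$, which lies in $\Delta'$. The same applies to the part from $o$ to $\tilde q$. □

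*Proof of theorem 3.1:* The space $K\times K$ is proper and CAT(0). Let $\Delta$ be the diagonal and $\Delta'$ the graph of $\omega$. Both are closed. Both are convex, because the geodesics of a product are the pairs of constant-speed geodesics in the factors, and these sets are graphs of isometries. Lemma 2.3 now proves (i). It also shows that $Q_1$ is proper and is a simple branched cover over $\Delta$.

For (ii) we verify (3.1) with $o=(0,0)$. If $p=(z,\omega z)$ and $m=(w,w)$, then
$$d(p,m)^2=d(z,w)^2+d(\omega z,w)^2\ \ge\ \tfrac12\,d(z,\omega z)^2=2|z|^2=d(p,o)^2.$$
By lemma 3.2, the preimage of $\Delta'$ is a closed convex subset of $Q_1$. The map $Q_2\to Q_1$ is proper, is a double cover off this subset, and is a bijection over it. A second application of lemma 2.3 completes the proof. □

## 4. Branched covers of the square of a Fermat curve

Fix $n\ge3$ and let $F\subseteq\mathbb CP^2$ be the smooth curve with affine equation $x^n+y^n=1$. The group $\mu_n\times\mu_n$ acts on it by multiplying $x$ and $y$ by $n$th roots of unity. The quotient map is
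$$\beta=x^n:F\to\mathbb CP^1.$$
It is branched over $0$, $1$ and $\infty$, with index $n$ at every point over them. We call these $3n$ points of $F$ *special*. The functions $x$, $y$ and $1/x$ are local coordinates at the special points over $0$, $1$ and $\infty$, respectively.

Choose $\zeta\in\mu_n$ with $\zeta\ne1$, and define
$$g_0(x,y)=(x,y),\qquad g_1(x,y)=(\zeta x,y),\qquad g_2(x,y)=(x,\zeta^{-1}y).$$
Let $\Delta_i\subseteq F\times F$ be the graph of $g_i$. The graphs $\Delta_i$ and $\Delta_j$ meet at the points $(p,g_ip)$ with $p$ fixed by $g_i^{-1}g_j$. These fixed points are as follows.

| automorphism | fixed points | action on the local coordinate |
|---|---|---|
| $g_0^{-1}g_1$ | $\beta^{-1}(0)$ | $x\mapsto\zeta x$ |
| $g_0^{-1}g_2$ | $\beta^{-1}(1)$ | $y\mapsto\zeta^{-1}y$ |
| $g_1^{-1}g_2$ | $\beta^{-1}(\infty)$ | $1/x\mapsto\zeta/x$ |

So any two of the graphs meet transversely, and no point lies on all three.

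Let $Y\to F\times F$ be a connected finite unbranched cover, and let $D_i$ be the preimage of $\Delta_i$. Suppose that for each $i$ we have a line bundle $L_i$ on $Y$ and a section $s_i$ of $L_i^{\otimes2}$ with divisor $D_i$. We call
$$X=\{(t_0,t_1,t_2)\in L_0\oplus L_1\oplus L_2\mid t_i^2=s_i\text{ for }i=0,1,2\}$$
a *surface of type $(n,\zeta)$*.

It is smooth, because the $D_i$ are smooth and cross normally. It is projective, because it is finite over $Y$. The group $(\mathbb Z/2)^3$ acts on it by changing the signs of the $t_i$, with quotient $Y$. A small loop around $D_i$ changes the sign of $t_i$ alone, so $X$ is connected.

**Theorem 4.1.** *Let $X$ be a surface of type $(n,\zeta)$.*

(i) *If $\zeta\ne e^{\pm2\pi i/n}$, then $X$ admits a locally CAT(0) metric, and is aspherical.*

(ii) *If $\zeta=e^{\pm2\pi i/n}$, then $X$ contains a smoothly embedded 2-sphere of self-intersection $-2$, and is not aspherical.*

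Before proving this we check that it is not vacuous.

**Lemma 4.2.** *For all $n$ and $\zeta$ as above, there is a surface of type $(n,\zeta)$ defined over a number field.*

*Proof:* Let $F'\to F$ be the unbranched cover with group $H_1(F;\mathbb Z/2)$, and take $Y=F'\times F'$. Pullback to $F'$ kills $H^1(F;\mathbb Z/2)$ by construction. It also kills $H^2(F;\mathbb Z/2)$, because $F$ has positive genus and so the cover has even degree. By the Künneth formula, pullback to $Y$ kills $H^2(F\times F;\mathbb Z/2)$.

Therefore the class of $D_i$ is $2\alpha_i$ for some $\alpha_i\in H^2(Y;\mathbb Z)$. This class $\alpha_i$ has type $(1,1)$, so it is the Chern class of a line bundle. Since $\operatorname{Pic}^0(Y)$ is divisible, we may adjust that bundle to obtain $L_i$ with $L_i^{\otimes2}\cong\mathcal O(D_i)$.

Unbranched covers of $F$ are defined over $\overline{\mathbb Q}$, so $Y$ and the $D_i$ are too. The square roots of $\mathcal O(D_i)$ form a finite subscheme of the Picard scheme of $Y$, so they are also defined over $\overline{\mathbb Q}$. We may then choose the $s_i$ over $\overline{\mathbb Q}$. □

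The proof of (i) uses the metric results above. The proof of (ii) is purely topological.

*Proof of theorem 4.1(i):* Write $\zeta=e^{2\pi ik/n}$ with $2\le k\le n-2$. The real circle cuts $\mathbb CP^1$ into two triangles with vertices $0$, $1$ and $\infty$. Make each of them a Euclidean equilateral triangle of side 1, and pull the metric back by $\beta$. Then $\mu_n\times\mu_n$ acts on $F$ by isometries. The metric is flat except at the special points. At each of these $2n$ triangles meet, giving a cone angle of $2\pi n/3\ge2\pi$.

Multiplying the local coordinate at a special point by $e^{2\pi i/n}$ advances the surrounding triangles by two steps. This is a rotation through $2\pi/3$. According to the table, at each of its fixed points $g_i^{-1}g_j$ moves every direction a distance
$$\frac{2\pi}{3}\min(k,n-k)\ \ge\ \frac{4\pi}{3}.$$
So all these rotations are wide.

Give $F\times F$ the product metric and $X$ the pulled-back metric. Fix a point $o$ of $F\times F$ and a small open ball $B$ about it. We may suppose that $B$ is isometric to a ball about the vertex in a product of two cones of angle at least $2\pi$. We may also suppose that it is evenly covered by $Y$, and meets only those graphs that contain $o$. Identify $B$ with one of its sheets in $Y$. Over this sheet, $X$ is the fiber product of the three double covers $t_i^2=s_i$.

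If $o\notin\Delta_i$, then the $i$th double cover is trivial over $B$.

If $o\in\Delta_i$, then after applying the isometry $1\times g_i^{-1}$ we may regard $B$ as a ball about the vertex of $K\times K$, with $\Delta_i$ as the diagonal. In the coordinates of section 3, $B-\Delta_i$ is a ball in $\mathbb C^2$ with a complex line removed. It has only one connected double cover. The $i$th double cover restricts to this one, since $s_i$ vanishes simply along $D_i$. It is proper over $B$ and has one point over each point of $\Delta_i$. It is therefore homeomorphic over $B$ to the cover $s^2=w-z$.

If $o$ also lies on a second graph $\Delta_j$, then in the same coordinates $\Delta_j$ is the graph of the wide rotation $\omega$ induced by $g_i^{-1}g_j$. The same argument identifies the $j$th double cover with $t^2=w-\omega z$.

So each point of $X$ over $o$ has a neighborhood which is homeomorphic over $B$ to one of three models: $B$ itself, its preimage in $Q_1$, or its preimage in $Q_2$. This homeomorphism preserves the lengths of paths, so it is an isometry on a smaller ball. By theorem 3.1, $X$ is locally CAT(0). It is compact, hence complete, and theorem 2.1 shows that it is aspherical. □

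*Proof of theorem 4.1(ii):* We treat $\zeta=e^{2\pi i/n}$. For the other value, exchange the upper and lower half-planes in what follows. The proof has three steps.

**(A) A triangle with its sides on the three graphs.** Let $T\subseteq F$ be the closure of the set of points
$$\bigl(b^{1/n},\,(1-b)^{1/n}\bigr),\qquad \operatorname{Im}b<0,$$
where the roots are the principal ones. This is one of the triangles lying over the lower half-plane. Writing $\bar p$ for the complex conjugate of $p=(x,y)$, we examine its three sides.

- Over $0<b<1$, both $x$ and $y$ are real. So $\bar p=g_0p$.
- Over $b<0$, we have $\arg x=-\pi/n$ and $y$ is real. So $\bar p=g_1p$.
- Over $b>1$, $x$ is real and $\arg y=\pi/n$. So $\bar p=g_2p$.

At an interior point of $T$ no equation $\bar p=g_ip$ can hold, since it would force $\beta(p)$ to be real.

Embed $F$ in $F\times F$ by $\iota(p)=(p,\bar p)$. We have shown that the interior of $\iota(T)$ misses the graphs, and that one side lies on each graph. Distinct graphs meet only at pairs of special points. So $\iota(T)\cap\Delta_i$ is exactly one closed side of $\iota(T)$.

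Since $T$ is simply connected, $\iota(T)$ lifts to a triangle $T'$ in $Y$. We define $S$ to be the preimage of $T'$ in $X$.

**(B) $S$ is a smooth totally real surface.** The map $\tau(p,q)=(\bar q,\bar p)$ is an antiholomorphic involution of $F\times F$ with fixed set $\iota(F)$. It preserves each $\Delta_i$, because $\overline{g_ip}=g_i^{-1}\bar p$.

Near a point of $\iota(F)\cap\Delta_i$, we may choose a holomorphic defining function $u$ for $\Delta_i$ satisfying $u\circ\tau=\bar u$. Indeed, if $\varphi$ is any defining function, then so is $c\varphi+\overline{c\varphi\circ\tau}$ for a suitable constant $c$.

Consequently, near each point of $\iota(T)$ there are holomorphic coordinates $(u,v)$ in which $\tau$ is complex conjugation and the graphs through that point are coordinate axes. We use the same coordinates on $Y$. After changing their signs if necessary, one of the following holds.

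- At an interior point, no $D_i$ is present and $T'$ is the real plane.
- At a point of an open side, the branch locus is $u=0$ and $T'$ is the real half-plane $u\ge0$.
- At a vertex, the branch locus is $uv=0$ and $T'$ is the real quadrant $u,v\ge0$. Here we use the fact that the interior of $T'$ misses both axes.

A nonvanishing holomorphic function has local square roots. So in the three cases we may take as holomorphic coordinates on $X$ the pairs
$$(u,v),\qquad(\sqrt u,v),\qquad(\sqrt u,\sqrt v).$$
In each case $S$ is the set where both coordinates are real. Thus $S$ is a closed, smooth, totally real surface in $X$.

**(C) $S$ is an essential sphere.** The group $(\mathbb Z/2)^3$ acts on $S$ with quotient $T'$. Points over the open side on $D_i$ are fixed by the $i$th sign change and by no other nontrivial element. Points over a vertex have stabilizers of order 4. So $S$ is made of 8 triangles, 12 edges and 6 vertices. It is connected, because the three sign changes generate the group. Since $\chi(S)=2$, it is a sphere.

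Multiplication by $\sqrt{-1}$ identifies the tangent bundle of a totally real surface with its normal bundle. This identification reverses the orientation that the normal bundle receives from the complex orientation of $X$. Therefore
$$S\cdot S=-\chi(S)=-2.$$
So $S$ is nonzero in $H_2(X;\mathbb Q)$, and in particular $\pi_2(X)\ne0$. □

*Remark:* The boundary between the two cases is visible in the flat metric. For $k=1$ the rotations are through $2\pi/3$, which is not wide. For $k=2$ they are through $4\pi/3$. The quintic is the first Fermat curve for which these two values of $\zeta$ are conjugate.

## 5. Applications

The definition of a surface of type $(n,\zeta)$ is algebraic, and $F$ is defined over $\mathbb Q$. So if $X$ has type $(n,\zeta)$, then $X^\sigma$ has type $(n,\sigma\zeta)$. The condition in theorem 4.1, on the other hand, is not preserved by $\sigma$. This gives the answer to Catanese's question.

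**Theorem 5.1.** *Let $\sigma$ be an automorphism of $\mathbb C$ which acts on the roots of unity neither as the identity nor as inversion. For every $m\ge2$ there is a smooth projective variety $X$ of dimension $m$, defined over a number field, with the following properties.*

(i) *$X$ is aspherical, and admits a locally CAT(0) metric.*

(ii) *$X^\sigma$ is not aspherical. In fact the Hurewicz map $\pi_2(X^\sigma)\to H_2(X^\sigma;\mathbb Q)$ is nonzero.*

*Proof:* Choose a root of unity that $\sigma$ does not fix and another that it does not invert. Let $n$ be a common multiple of their orders. Then $\sigma$ acts on $\mu_n$ neither trivially nor by inversion. So
$$\zeta=\sigma^{-1}\bigl(e^{2\pi i/n}\bigr)$$
is a primitive $n$th root of unity different from $e^{\pm2\pi i/n}$.

By lemma 4.2 there is a surface $X$ of type $(n,\zeta)$ defined over a number field. Its conjugate $X^\sigma$ has type $(n,e^{2\pi i/n})$. Theorem 4.1 proves the case $m=2$. For larger $m$, take the product of $X$ with $m-2$ copies of $F$. □

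Dimension 2 is the least possible, because conjugation preserves the genus of a curve. For the smallest instance of the construction, take $n=5$, $\zeta=e^{4\pi i/5}$, and any $\sigma$ that cubes the fifth roots of unity.

A group $G$ is *good*, in the sense of Serre [15, I.2.6], if $H^q(\widehat G;M)\to H^q(G;M)$ is an isomorphism for every $q$ and every finite $G$-module $M$. Here $\widehat G$ is the profinite completion. Arithmetic groups with the congruence subgroup property are a known source of groups that are not good [9]. The following example needs no arithmetic input of that kind.

**Corollary 5.2.** *There is an aspherical smooth projective surface $X$ and a class in $H^2(X;\mathbb Z/3)$ whose pullback to every finite covering space is nonzero. In particular, $\pi_1(X)$ is not good.*

*Proof:* Let $X$ be a surface as in theorem 5.1, and let $S\subseteq X^\sigma$ be the sphere of theorem 4.1(ii). The Poincaré dual of $S$ evaluates to $-2$ on $S$, and this is nonzero modulo 3. The sphere lifts to every covering space of $X^\sigma$, so the reduction of this class modulo 3 survives in all of them. By the comparison recalled in section 2, the corresponding class on $X$ survives in every finite cover of $X$.

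Since $X$ is aspherical, this is a class in $H^2(\pi_1(X);\mathbb Z/3)$. If it came from the profinite completion, it would come from a finite quotient. It would then vanish on a subgroup of finite index, which it does not. □

**Corollary 5.3.** *There are smooth projective surfaces whose fundamental groups $G$ and $G'$ have isomorphic profinite completions, such that $G$ is the fundamental group of a closed aspherical 4-manifold and $b_2(G')<b_2(G)$.*

*Proof:* With $X$ a surface as in theorem 5.1, take $G=\pi_1(X)$ and $G'=\pi_1(X^\sigma)$. Their profinite completions are isomorphic. By Hopf's theorem, $H_2(G';\mathbb Q)$ is the quotient of $H_2(X^\sigma;\mathbb Q)$ by the span of the spherical classes, and this span is nonzero. Therefore
$$b_2(G')<b_2(X^\sigma)=b_2(X)=b_2(G). \qquad\square$$

*Remark:* Our construction detects $\sigma$ only through its action on the roots of unity. The identity and complex conjugation certainly preserve asphericity. I do not know whether any other element of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ does.
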